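\documentclass[a4paper,fontsize=10pt,parskip=half,abstract=true]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ol}{\overline}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\J}{\operatorname{J}}
\newcommand{\core}{\operatorname{O}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Pic}{\operatorname{Pic}}
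\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\HH}{\operatorname{HH}}

\title{On Morita equivalences between $2$-blocks of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle
\begin{abstract}\noindent
Let $A$ and $B$ be $2$-blocks of finite solvable groups over a complete discrete valuation ring of characteristic $0$ with algebraically closed residue field. We prove that every Morita equivalence between $A$ and $B$ is basic. Hence Morita equivalent $2$-blocks of solvable groups have isomorphic defect groups and fusion systems, which is false over the residue field. Together with a theorem of Zhang and Zhou, our result classifies the $2$-blocks with one simple module of arbitrary finite groups up to Morita equivalence. The smallest non-nilpotent blocks of this kind were studied in [Landrock--Sambale, 2017].
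\end{abstract}

\textbf{Keywords:} Morita equivalence, defect group, solvable group, one Brauer character, Picard group\\
\textbf{AMS classification:} 20C05, 20C11, 20C20

\section{Introduction}
This paper deals with the question of how much of a finite group is remembered by the algebra structure of one of its blocks. We fix a $p$-modular system $(K,\cO,F)$ in which $F=\cO/(\pi)$ is algebraically closed and $K$ contains enough roots of unity for the groups considered. Blocks and Morita equivalences are taken over $\cO$ unless stated otherwise.

Landrock--Sambale~\cite{LS} computed the center of a non-nilpotent $2$-block with one simple module and elementary abelian defect group of order $16$. The block algebra itself was later determined by Eaton~\cite{Eaton}. The general problem behind these papers is to classify all blocks with one simple module up to Morita equivalence. For nilpotent blocks the answer has two parts. By Puig~\cite{PuigNil}, such a block is Morita equivalent to $\cO D$ for a $p$-group $D$, and by Roggenkamp--Scott~\cite{RS} and Weiss~\cite{Weiss} the group $D$ is unique. The first part was recently generalized by Zhang--Zhou~\cite{ZZ}, building on \cite{JZZ}: every block with one simple module is Morita equivalent to a block of a solvable group. It remains to decide when two blocks of solvable groups are Morita equivalent.

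This is an instance of an old open problem, namely whether Morita equivalent blocks have isomorphic defect groups (see \cite{Scott}). A stronger folklore conjecture predicts that every Morita equivalence is \emph{basic}, that is, given by a bimodule with endopermutation source (see \cite{BKL,LM}). This is true for nilpotent blocks \cite[Theorem~8.2]{Puig}. Livesey--Marchi~\cite{LM} proved it for self-equivalences of blocks with a normal defect group $D$, provided that $p>2$ or that $D/[D,D]$ has no direct factor of order $2$. The $F^*$-Theorem of Roggenkamp--Scott (see \cite{Hertweck,HK}) describes the automorphisms of the $p$-adic group ring of a group with a self-centralizing normal $p$-subgroup $N$, but it assumes that the kernel of the map to the group ring of $G/N$ is preserved. The prime $2$ is delicate for another reason: there are non-isomorphic $2$-groups with isomorphic group algebras over $F$ \cite{GMR}.

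From now on let $p=2$. We solve the problem for solvable groups.

\begin{Theorem}\label{main}
Every Morita equivalence between $2$-blocks of finite solvable groups is basic. In particular, Morita equivalent $2$-blocks of solvable groups have isomorphic defect groups and isomorphic fusion systems.
\end{Theorem}

This follows from a more precise statement. For $\alpha\in H^2(L,F^\times)$ let $\cO_\alpha L$ be the twisted group algebra defined by the canonical lift of $\alpha$ to $\cO^\times$.

\begin{Theorem}\label{twisted}
For $i=1,2$ let $L_i$ be a finite group with $\C_{L_i}(\core_2(L_i))\le\core_2(L_i)$, and let $\alpha_i\in H^2(L_i,F^\times)$. Suppose that $L_1$ or $L_2$ is solvable. Then every Morita equivalence between $\cO_{\alpha_1}L_1$ and $\cO_{\alpha_2}L_2$ is induced by an algebra isomorphism which sends the elements of $L_1$ to scalar multiples of elements of $L_2$. In particular, the two algebras are Morita equivalent if and only if $(L_1,\alpha_1)\cong(L_2,\alpha_2)$.
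\end{Theorem}

\begin{Corollary}\label{onesimple}
Let $B$ be a $2$-block of an arbitrary finite group with $l(B)=1$. Up to isomorphism there is exactly one pair $(L,\alpha)$, with $L$ solvable and $\core_{2'}(L)=1$, such that $B$ is Morita equivalent to $\cO_\alpha L$. Two such blocks are Morita equivalent, or derived equivalent, if and only if their pairs are isomorphic.
\end{Corollary}

The existence of the pair is the theorem of Zhang--Zhou. This is the only place where the classification of the finite simple groups enters.

In Section~2 we adapt the methods behind the $F^*$-Theorem to our situation, and in Section~3 we descend to the Witt vectors. The main new steps come next. In Section~4 support varieties show that a Morita equivalence respects the sections of involutions. This reduces Theorem~\ref{twisted} to the case where $\core_2(L_1)$ is elementary abelian. In Section~5 we recognize linear characters of odd order in that case by means of an Ext algebra. The proofs are completed in Section~6. The last section treats Picard groups and local symmetric algebras with small center. For background we refer to \cite{Benson,Lbook,habil}.

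\section{Tools from integral representation theory}
We write $\ol X:=X/\pi X$ for an $\cO$-module $X$. For a finite group $G$ let $Z_G:=\core_{2'}(G)$ and $Q_G:=\core_2(G)$, and let $D_G$ be a Sylow $2$-subgroup. We call $G$ \emph{reduced} if $Z_G$ is central and $\C_G(Q_G)=Z_G\times\Z(Q_G)$. The following facts are standard. A solvable group is reduced as soon as $Z_G$ is central. If $G$ is reduced, then so are the centralizers of its $2$-subgroups and its normal subgroups containing $Z_G$, and all of them have $2'$-core $Z_G$. Moreover, $\C_G(Q_G/\Phi(Q_G))=Z_G\times Q_G$, so that $G/N$ is reduced for every normal subgroup $N\le\Phi(Q_G)$.

Throughout, $G$ and $H$ are reduced, $e\in\cO Z_G$ and $f\in\cO Z_H$ are primitive idempotents, and
\[A:=\cO Ge,\qquad B:=\cO Hf,\qquad Q:=Q_G,\qquad D:=D_G.\]
These are exactly the algebras occurring in Theorem~\ref{twisted}. We often omit $e$ and $f$ when group elements are regarded as elements of $A$ and $B$. An $A$-$B$-bimodule $M$ is an $\cO[G\times H]$-module via $(g,h)m=gmh^{-1}$. Let $X(G):=\Hom(G/Z_G,\cO^\times)$. For $\lambda\in X(G)$ and $\mu\in X(H)$ we denote by $\lambda M\mu$ the bimodule $M$ with the new action $g\cdot m\cdot h=\lambda(g)\mu(h)gmh$.

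\begin{Lemma}\label{facts}
Let $T$ be the set of involutions of $G/Q$, and let $Q\le P\le D$.
\begin{enumerate}[(i)]
\item The image of $A^Q$ in $\cO[G/Q]e$ lies in $\cO e+2\cO Te+4\cO[G/Q]e$. In particular, $A^P$ is local.
\item $A$ is a block with defect group $D$, and $F\C_G(U)e$ is indecomposable for every $U\le D$.
\item Every unit of $A$ normalizing $\cO^\times P$ lies in $(A^P)^\times\N_G(P)$.
\item If $\lambda\in X(G)$ and $\lambda A\cong A$, then $\lambda=1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) We argue as in \cite[Section~2]{Hertweck}. The $Q$-class sum of $g\in G$ maps to $|Q:\C_Q(g)|\,gQ$. If this index is $1$, then $g\in Z_GQ$. If it is $2$, then $g^2$ centralizes $Q/\Phi(Q)$, and so $g^2\in Z_GQ$. The last claim follows since the kernel of $A\to F[G/Q]e$ lies in $\J(A)$.

(ii) By (i), $\Z(A)$ is local, and $e$ is not annihilated by the Brauer homomorphism at $D$. The same applies to the reduced group $\C_G(U)$.

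(iii) Let $bxb^{-1}=\epsilon(x)\gamma(x)$ for $x\in P$, where $\epsilon$ is a linear character and $\gamma$ an automorphism of $P$. Then $\cO Pb$ is a direct summand of the permutation $\cO[P\times P]$-lattice $A$. Hence it is isomorphic to $\cO Pg$ for some $g\in\N_G(P)$. Comparing vertices and sources, we see that $\epsilon=1$ and that $\gamma$ is induced by an element of $Pg$.

(iv) There is a unit $b$ with $bgb^{-1}=\lambda(g)g$ for $g\in G$. By (iii), $\lambda$ is trivial on $D$ and $b\in A^D$. By (i), the image of $b$ in $F[G/Q]e$ is a scalar. Thus $\lambda\equiv1\pmod\pi$, and $\lambda$ has $2$-power order.
\end{proof}

\begin{Theorem}[Weiss]\label{weiss}
Let $P$ be a finite $2$-group and let $X$ be an $\cO P$-lattice.
\begin{enumerate}[(i)]
\item If $X$ is free over $N\unlhd P$ and $X^N$ is a permutation lattice, then $X$ is a permutation lattice.
\item If $X/2X$ is a permutation module over $\cO/2\cO$, then $X$ is a direct sum of lattices $\Ind_U^P(\epsilon)$ with $\epsilon\in\Hom(U,\{\pm1\})$.
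\item If $X/2\pi X$ is a permutation module over $\cO/2\pi\cO$, then $X$ is a permutation lattice.
\end{enumerate}
\end{Theorem}
\begin{proof}
These results go back to \cite{Weiss}. For our ring $\cO$, part (i) is \cite[Theorem~1.2]{MSZ}. For completeness we prove (ii) by induction on $|P|$. We may assume that $X$ is indecomposable. Matrices of finite order which are congruent to $1$ modulo $4$ are trivial. So if $P$ acts trivially on $X/2X$, then it acts on $X$ through an elementary abelian group, and the maps $(1-g)/2$ are commuting idempotents. In this case $X$ has rank $1$.

Otherwise let $U<P$ be a point stabilizer for $X/2X$. The Brauer quotient $Y:=\ol X(U)$ has a non-zero free $F[\N_P(U)/U]$-summand. By induction applied to $U$, we have $Y=\bigoplus_\epsilon Y_\epsilon$, where $Y_\epsilon$ is the image of the $\epsilon$-eigenspace of $U$ in $X$. These summands are permuted by $\N_P(U)$. Choose $\epsilon$ and an $\epsilon$-eigenvector $x$ such that $y:=\sum_{g\in\N_P(U)/U}gx$ is non-zero in $Y$. Then the $\epsilon$-component of $y$ is non-zero, so some $U$-homomorphism $\xi\colon X\to\epsilon$ does not vanish on $y$ modulo $\pi$. Now $x$ and $\xi$ induce maps $\Ind_U^P(\epsilon)\to X\to\Ind_U^P(\epsilon)$. On the Brauer quotient $F[\N_P(U)/U]$ their composite does not annihilate the socle, so it is invertible there. Since $\Ind_U^P(\epsilon)$ is indecomposable, the composite is an automorphism, and $X\cong\Ind_U^P(\epsilon)$.

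In (iii), each $\epsilon$ from (ii) is a summand of the restriction of $X$ to $U$. The Krull--Schmidt Theorem gives $\epsilon\equiv1\pmod{2\pi}$, that is, $\epsilon=1$.
\end{proof}

From now on $M$ is an $A$-$B$-bimodule inducing a Morita equivalence. It gives a bijection $\Irr(A)\to\Irr(B)$, $\chi\mapsto\chi'$, which preserves decomposition numbers and heights, and $|D|=|D_H|$ (see \cite{BroueIso}). For an isomorphism $\phi\colon A\to B$ let ${}_\phi B$ be the bimodule $B$ with left action through $\phi$. We call $M$ \emph{monomial} if $M\cong{}_\phi B$ with $\phi(\cO^\times G)=\cO^\times H$. Theorem~\ref{twisted} says that $M$ is monomial if $H$ is solvable.

\begin{Proposition}\label{linear}
The bimodule $M$ is monomial if and only if it has a source of rank $1$. In this case $\lambda^{-1}M$ has trivial source for some $\lambda\in X(G)$ of $2$-power order.
\end{Proposition}
\begin{proof}
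A monomial bimodule is induced from a lattice of rank $1$. Conversely, let $M$ have a source of rank $1$, and let $Q\le P\le D$. The restriction $M_{P\times H}$ has endomorphism ring $A^P$, so it is indecomposable. Its vertices meet $P\times 1$ and $1\times H$ trivially, as $M$ is projective on both sides. They project onto $P$, as $1\in A^P$ is not a trace from a proper subgroup. Hence a vertex is the graph $\Delta_P$ of an embedding $\psi\colon P\to H$, and the source is given by a linear character $\lambda_P$ of $P$. Since vertex-source pairs are conjugate in $P\times H$, the character $\lambda_P$ is uniquely determined by $M$. Thus it is $\N_G(P)$-invariant. Restricting $\Ind_{\Delta_D}^{D\times H}(\lambda_D)$ to $P\times H$ shows that $\lambda_P=\lambda_D|_P$. Every Sylow intersection contains $Q$. So by Alperin's Fusion Theorem and the Focal Subgroup Theorem, $\lambda_D$ extends to some $\lambda\in X(G)$ of $2$-power order. We replace $M$ by $\lambda^{-1}M$, which has trivial source.

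Fix $\psi$ for $P=D$. Then $M_{D\times H}$ is a summand of ${}_\psi B$. The latter is indecomposable, because $\psi(D)$ is a Sylow subgroup of $H$. Thus $M_{D\times H}\cong{}_\psi B$. An element of $D$ acts trivially on all simple $A$-modules if and only if it lies in $Q$, and similarly for $B$. Therefore $\psi(Q)=Q_H$.

Let $\Gamma:=\N_{G\times H}(\Delta_Q)$. Since $\Delta_Q$ is a vertex of $M_{Q\times H}$ and of $M_{G\times Q_H}$, the Frattini argument shows that $\Gamma$ projects onto $G$ and onto $H$. A Sylow $2$-subgroup of $\Gamma$ is $(\Z(Q)\times1)\Delta_D$. The Brauer quotient $Y:=M(\Delta_Q)=F\Z(Q_H)f$ is an $F\Gamma$-module which is free of rank $1$ over $F\Z(Q)$. Consider the set of $F^\times\Z(Q)$-orbits on its free generators. The abelian group $(F\Z(Q))^\times/F^\times\Z(Q)$ has $2$-power exponent and acts regularly on this set, compatibly with $\Gamma$. Our Sylow subgroup fixes the orbit of $f$. Since restriction to a Sylow subgroup is injective on the relevant group $H^1$, some orbit is fixed by $\Gamma$.

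Let $y$ lie in this orbit, and let $\Gamma_0$ be the stabilizer of the line $Fy$. Then $\Gamma_0$ contains $\Delta_Q$ and $Z_G\times Z_H$, and it is a complement of both $\Z(Q)\times1$ and $1\times\Z(Q_H)$ in $\Gamma$. Hence $\Gamma_0/(Z_G\times Z_H)$ is the graph of an isomorphism $G/Z_G\to H/Z_H$. Let $\epsilon\colon\Gamma_0\to\cO^\times$ be the lift of odd order of the character afforded by $Fy$. Setting $\phi(ge):=\epsilon(g,h)hf$ for $(g,h)\in\Gamma_0$, we obtain a monomial bimodule $M':={}_\phi B$ with trivial source and with $M'(\Delta_Q)\cong\Ind_{\Gamma_0}^\Gamma(Fy)\cong Y$. As $\N_{G\times H}(\Delta_D)\le\Gamma$, the modules $M$ and $M'$ have the same Brauer quotient at their common vertex $\Delta_D$. By \cite[Theorem~3.2]{BroueScott}, $M\cong M'$.
\end{proof}

\begin{Lemma}\label{graded}
Suppose that $\lambda M\mu\cong M$, where $\lambda\in X(G)$ has prime order $q$ and $\mu\in X(H)$. Then $\mu$ has order $q$. Let $G_0:=\ker\lambda$ and $H_0:=\ker\mu$. There is a decomposition $M=\bigoplus_{\zeta^q=1}M_\zeta$ with $gM_\zeta h=M_{\zeta\lambda(g)\mu(h)}$, and $M_1$ induces a Morita equivalence between $A_0:=\cO G_0e$ and $B_0:=\cO H_0f$.
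\end{Lemma}
\begin{proof}
The first claim follows from Lemma~\ref{facts}(iv). There is an $\cO$-automorphism $t$ of $M$ with $t(gmh)=\lambda(g)\mu(h)g\,t(m)h$, and $t^q$ is a unit of $\End_{G\times H}(M)=\Z(A)$. If $q$ is odd, this unit has a $q$-th root in $\Z(A)$, and we may assume that $t^q=1$. Let $q=2$. Modulo $2$, the map $t$ is given by an element of $\Z(A/2A)$, and such elements lift to $\Z(A)$. So we may assume that $t\equiv1\pmod2$. Then $t^2=1+4z$ with $z\in\Z(A)$. Hensel's Lemma gives $w\in\Z(A)$ with $w^2+w=z$. After dividing $t$ by $1+2w$, we have $t^2=1$ and still $t\equiv1\pmod2$.

In both cases $M$ is the direct sum of the eigenspaces $M_\zeta$ of $t$. They are isomorphic right $B_0$-modules, so $M_1$ is a progenerator. Since $M=M_1\otimes_{B_0}B$, we have $\End_{B_0}(M_1)=\{a\in A: aM_1\subseteq M_1\}=A_0$.
\end{proof}

For normal $2$-subgroups $N\unlhd G$ and $N'\unlhd H$ let ${}^NM$ and $M^{N'}$ be the left and right fixed points. We say that $N$ \emph{corresponds} to $N'$ if ${}^NM=M^{N'}$. Equivalently, $N\le\ker\chi$ if and only if $N'\le\ker\chi'$. In this case the kernels of $A\to\cO[G/N]e$ and $B\to\cO[H/N']f$ correspond under the Morita equivalence, and ${}^NM$ induces a Morita equivalence between these quotients.

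Part (a) of the next result is a twisted Morita version of the $F^*$-Theorem. The idea of squaring a linear combination of involutions is taken from Hertweck~\cite[Section~2]{Hertweck}.

\begin{Proposition}\label{Fstar}
The bimodule $M$ is monomial in each of the following cases:
\begin{enumerate}[(a)]
\item $Q$ corresponds to $Q_H$.
\item In the situation of Lemma~\ref{graded}, the bimodule $M_1$ is monomial.
\end{enumerate}
\end{Proposition}
\begin{proof}
In case (a), $Q$ acts trivially on $M^{D_H}$, so $M_{Q\times D_H}$ is a permutation lattice by Theorem~\ref{weiss}(i). The groups $Q$ and $Q_H$ act freely on a permutation basis, and they have the same orbits. A point stabilizer in $Q\times Q_H$ is therefore the graph of an isomorphism $\psi\colon Q\to Q_H$. It is a vertex of the indecomposable trivial source module $M_{Q\times H}$. Since ${}_\psi B$ is indecomposable, $M_{Q\times H}\cong{}_\psi B$. Thus $M\cong{}_\phi B$ for an isomorphism $\phi$ extending $\psi$. In this case we put $H_0:=H$ and $B_0:=B$.

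In case (b), $M=M_1\otimes_{B_0}B\cong{}_\phi B$, where $\phi(\cO^\times G_0)=\cO^\times H_0$ and $\phi(G)\subseteq B_0^\times H$. In both cases $\phi(G)$ normalizes $\cO^\times Q_0$, where $Q_0:=\core_2(H_0)=H_0\cap Q_H$. Lemma~\ref{facts}(iii) for $H_0$ yields $\phi(G)\subseteq(B_0^{Q_0})^\times H$.

Let $\tilde H:=H/Q_H$ and $\tilde B:=\cO\tilde Hf$, and let $T$ be the set of involutions of $\tilde H$. We use a basis of $\tilde B$ which consists of group elements and contains $1$ and $T$. By Lemma~\ref{facts}(i) for $H_0$, the image of $\phi(x)$ in $\tilde B$ has the form
\[\rho(x)=\omega(x)\bigl(1+2y(x)\bigr)h(x)\qquad(x\in D),\]
where $\omega(x)\in\cO^\times$, $h(x)\in\tilde H$, and $y(x)\in\cO T+2\tilde B$ has coefficient $0$ at $1$. Absorbing elements of $Z_H$ into $\omega$, we may assume that $h\colon D\to\tilde H$ is a homomorphism. Then $\omega$ is multiplicative modulo $4$, and $\ol y\colon D\to FT$ is a $1$-cocycle for the conjugation action through $h$. The $\cO[D\times D_H]$-lattice $X:=M^{Q_H}$ is $\tilde B$ with the action $(x,d)b=\rho(x)bd^{-1}$. By Theorem~\ref{weiss}(i) and Proposition~\ref{linear}, it suffices to show that some twist of $X$ by a linear character of $D$ is a permutation lattice.

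The $\tilde B$-lattice $\Ind_{D_HZ_H}^H(\cO f)$ has odd rank $r$. After a twist, $\rho(x)$ and $h(x)$ have the same determinant on this lattice for all $x\in D$. Then $\omega^r\equiv1$ and hence $\omega\equiv1\pmod2$. We claim:
\begin{equation}\label{claim}
\text{if $h(x)$ commutes with $\tau\in T$, then the coefficient of $\tau$ in $\ol y(x)$ is $0$.}
\end{equation}
We use induction on the order of $x$. Write $h:=h(x)$ and $\rho(x)=(1+2\eta)h$, so that $\ol\eta\in F+\ol y(x)$. Let $\kappa\colon\tilde B\to\cO\C_{\tilde H}(h)f$ be the truncation map. Apply Theorem~\ref{weiss}(ii) to the action $b\mapsto\rho(x)bh^{-1}=(1+2\eta)\,{}^hb$ of $\langle x\rangle$. The summands of rank $1$ provide elements $m_i$ with $(1+2\eta)\,{}^hm_i=\pm m_i$ such that the $\kappa(\ol m_i)$ form a basis of $F\C_{\tilde H}(h)f$. We apply $\kappa$, use $\kappa({}^hm_i)=\kappa(m_i)$ and divide by $2$. This gives $\kappa(\ol\eta\,\ol m_i)\in\{0,\kappa(\ol m_i)\}$.

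If the $\langle h\rangle$-orbit of $\tau\in T$ has length $j>1$, then the sum of the coefficients of $\ol y(x)$ on this orbit is the coefficient of $\tau$ in $\ol y(x^j)$. It vanishes by induction. Hence $\ol\eta=\kappa(\ol\eta)+{}^hw-w$ for some $w$. Since $h$ fixes $\ol m_i$, it follows that $\kappa(\ol\eta\,\ol m_i)=\kappa(\ol\eta)\kappa(\ol m_i)$. Thus $\kappa(\ol\eta)$ is an idempotent in $F+FT$. But no involution occurs in the square of an element of $F+FT$. Indeed, if $\tau,\tau'\in T$ and $\tau\tau'\in TZ_H$, then $\tau$ and $\tau'$ commute, so that $\tau\tau'+\tau'\tau=0$. This proves \eqref{claim}.

By Shapiro's Lemma, \eqref{claim} says that $\ol y$ is a coboundary. After conjugating $\rho$ by an element of $1+2\cO T$, we have $\ol y=0$. Now the determinant gives $\omega\equiv1\pmod{2\pi}$. By Theorem~\ref{weiss}(iii), $X$ is a permutation lattice.
\end{proof}

\section{Descent to the Witt vectors}
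Let $\Pic(A)$ be the group of isomorphism classes of $A$-$A$-bimodules inducing Morita equivalences. The following use of Weiss' Theorem is similar to that in \cite{Lfocal}.

\begin{Lemma}\label{mod2}
If $\Theta\in\Pic(A)$ and $\Theta/2\Theta\cong A/2A$, then $\Theta\cong\lambda A$ for some $\lambda\in X(G)$ of $2$-power order.
\end{Lemma}
\begin{proof}
By Theorem~\ref{weiss}(ii) and Proposition~\ref{linear}, some such twist $\lambda^{-1}\Theta$ has trivial source. Its reduction is $\ol A$, and trivial source modules are determined by their reductions.
\end{proof}

Let $W\subseteq\cO$ be the ring of Witt vectors of $F$, with field of fractions $K_0$. The extension $K/K_0$ is finite and totally ramified. The scalars occurring in a monomial isomorphism are roots of unity which lie in $K$. So by the Noether--Deuring Theorem we may enlarge $K$ in order to prove that $M$ is monomial. We assume from now on that $K/K_0$ is a Galois extension, with group $\Sigma$.

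\begin{Proposition}\label{descent}
If $G$ has no subgroup of index $2$, then $M$ is obtained by extension of scalars from a Morita equivalence between $WGe$ and $WHf$.
\end{Proposition}
\begin{proof}
As a right $B$-module, $M\cong\cO\otimes_WP$ for a progenerator $P$ of $WHf$. Let $\mathcal E:=\End(P)$. Then $M$ is given by an isomorphism $\phi\colon A\to\cO\otimes\mathcal E$, which is unique up to conjugation by units. We first single out one conjugate. Fix a $W$-linear map $\phi_0\colon WGe\to\mathcal E$ with the same reduction as $\phi$. Since $\Z(\mathcal E)\to\Z(\mathcal E/2\mathcal E)$ is surjective, the map
\[\mathcal E/\Z(\mathcal E)\longrightarrow\Hom_W(WGe,\mathcal E),\qquad y\longmapsto[y,\phi_0(-)]\]
is injective modulo $2$. Let $C$ be a complement of its image. We call $\phi$ \emph{normalized} if $\phi\in\phi_0+\pi\cO\otimes C$. For $n\ge1$, conjugation by $1+\pi^ny$ changes $\phi$ by $\pi^n[y,\phi_0(-)]$ modulo $\pi^{n+1}$. Successive approximation therefore yields a normalized conjugate. A non-central unit which does not change $\ol\phi$ is a central multiple of some $1+\pi^ny$ with $n\ge 1$ and $\ol y$ non-central. So the normalized conjugate is unique. The group $\Sigma$ acts on the normalized isomorphisms.

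Let $\mathcal P$ be the kernel of $\Pic(A)\to\Pic(\ol A)$. We show that $\mathcal P=1$. An element of $\mathcal P$ which fixes every irreducible character is monomial by Proposition~\ref{Fstar}(a). As $X(G)$ has odd order, it has trivial source, and so it is trivial. Thus $\mathcal P$ acts faithfully on $\Irr(A)$. In particular, $\mathcal P$ is finite, and it is fixed pointwise by the subgroup $\Sigma_0\le\Sigma$ which fixes all roots of unity in $K$. Note that $|\Sigma:\Sigma_0|$ is a power of $2$.

We represent the elements of $\mathcal P$ by normalized automorphisms of $A$, taking $\phi_0=\mathrm{id}$. If $\mathcal P\ne1$, choose such an automorphism $\theta\ne\mathrm{id}$ with $\theta\equiv\mathrm{id}\pmod{\pi^a}$ and $a$ as large as possible. Every $2$-element $\sigma\in\Sigma$ satisfies $\sigma(\pi)\equiv\pi\pmod{\pi^2}$. Hence $\theta^{-1}\circ{}^\sigma\theta\equiv\mathrm{id}\pmod{\pi^{a+1}}$, and this congruence survives normalization. The choice of $a$ forces ${}^\sigma\theta=\theta$. Since $\Sigma$ is generated by $\Sigma_0$ and its $2$-elements, $\theta$ is defined over $W$. Then $\theta\equiv\mathrm{id}\pmod2$, and Lemma~\ref{mod2} gives a contradiction.

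For $\sigma\in\Sigma$ the bimodules ${}^\sigma M$ and $M$ have the same reduction. Since $\mathcal P=1$, they are isomorphic. So the normalized isomorphism belonging to $M$ is fixed by $\Sigma$.
\end{proof}

\section{Sections of involutions}
For a $2$-element $u\in G$ let $S(u)$ be the set of elements whose $2$-part is conjugate to $u$. For a class function $\delta$ let $\delta_u$ be the function which agrees with $\delta$ on $S(u)$ and vanishes elsewhere. By Lemma~\ref{facts}(ii), $u$ determines a unique $A$-subsection, and its contributions are $m^u_{\chi\psi}=(\chi_u,\psi)_G$. We extend the map $\chi\mapsto\chi'$ linearly to $K\Irr(A)$.

\begin{Proposition}\label{sections}
For every involution $u\in G$ there is an involution $v\in H$ such that $(\delta_u)'=(\delta')_v$ for all $\delta\in K\Irr(A)$. If $u\in\Z(D)$, then $v\in Q_H$.
\end{Proposition}
\begin{proof}
Let $Y$ be the restriction of $\ol M$ to $\langle u\rangle\times H$. It is projective over the subgroup $H$ of index $2$, so its support variety is a finite union of lines. Its stable endomorphism algebra is
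\[\ol A^{\langle u\rangle}/\Tr_1^{\langle u\rangle}(\ol A)\cong F\C_G(u)e,\]
which is indecomposable. If there were several lines, then by Carlson's Theorem~\cite{Carlson} we could write $Y=Y_1\oplus Y_2$ with non-projective modules whose varieties meet in $0$. There are no stable homomorphisms between such modules, a contradiction. So the variety of $Y$ is a single line.

Call an involution $v\in H$ a \emph{partner} of $u$ if $\ol M$ is not projective over $\langle(u,v)\rangle$. By Quillen's stratification, non-conjugate subgroups of order $2$ give different lines. Hence all partners of $u$ are conjugate in $H$. By symmetry, all involutions with a given partner are conjugate in $G$.

The character of $M$ is $\mu(g,h)=\sum_\chi\chi(g)\chi'(h^{-1})$. Suppose that $\mu(g,h)\ne0$ and that $g$ has $2$-part $u$. Then $\ol M$ is not projective over $\langle(u,h_2)\rangle$, where $h_2$ is the $2$-part of $h$. It follows that $\ol M$ is not projective over the subgroup of order $2$ of this cyclic group. That subgroup lies neither in $G$ nor in $H$. So $h_2$ is a partner of $u$. A partner $v$ exists, since $\chi(u)\ne0$ for $\chi$ of odd degree and hence $\mu(u,-)\ne0$. By symmetry we conclude:
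\[\mu(g,h)\ne0\quad\Longrightarrow\quad\bigl(g\in S(u)\Longleftrightarrow h\in S(v)\bigr).\]
The first claim now follows from $\delta'(h)=\frac1{|G|}\sum_g\delta(g)\mu(g^{-1},h^{-1})$.

In particular, $m^u_{\chi\chi}=m^v_{\chi'\chi'}$. If $u\in\Z(D)$ and $\chi$ has height $0$, then $|D|m^u_{\chi\chi}$ is odd (see \cite[Proposition~1.36]{habil}). On the other hand, $|\C_H(v)|_2\,m^v_{\chi'\chi'}$ is an integer. Thus $v$ centralizes a Sylow $2$-subgroup of $H$, and so $v\in\Z(Q_H)$.
\end{proof}

\begin{Proposition}\label{frattini}
Suppose that $H$ is solvable, that $M$ is defined over $W$, and that $\Phi(Q)\ne1$. Then some normal subgroup $1\ne N\le\Phi(Q)$ of $G$ corresponds to a normal subgroup $N'\le Q_H$ of $H$. Moreover, $G/N$ and $H/N'$ are reduced, and their $2'$-cores are the images of $Z_G$ and $Z_H$.
\end{Proposition}
\begin{proof}
Choose an involution $u\in\Phi(Q)\cap\Z(D)$, and let $v\in Q_H$ be as in Proposition~\ref{sections}. By Isaacs~\cite{Isaacs}, every irreducible Brauer character of a solvable group has a $2$-rational lift. Applying this to $H/Q_H$, we find for each $\phi\in\IBr(B)$ a $2$-rational lift $\chi'_\phi$ with $Q_H$ in its kernel. It occurs exactly once in the character of a projective $WH$-lattice, so it is afforded by a $WH$-lattice. Therefore the corresponding character $\chi_\phi\in\Irr(A)$ is afforded by a $WG$-lattice with simple reduction. The group $Q$ acts trivially on this lattice modulo $2$, and hence it acts through an elementary abelian quotient. Thus $u\in\ker\chi_\phi$ and $v\in\ker\chi'_\phi$ for all $\phi$.

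Let $\chi\in\Irr(A)$, and put $\delta:=\chi-\sum_\phi d_{\chi'\phi}\chi_\phi$. Both $\delta$ and $\delta'$ vanish on the elements of odd order. If $u\in\ker\chi$, then $\delta(us)=\delta(s)=0$ for all $s\in\C_G(u)$ of odd order, so $\delta_u=0$. Proposition~\ref{sections} gives $\delta'(v)=0=\delta'(1)$, that is, $v\in\ker\chi'$. The converse follows in the same way. Hence the normal closures $N$ of $u$ and $N'$ of $v$ correspond.

The claim about $G/N$ was noted in Section~2. Since $N\le\Phi(Q)$, the kernel of $\ol A\to F[G/N]e$ lies in $\J(\ol A)^2$. Therefore the kernel of $\ol B\to F[H/N']f$ lies in $\J(\ol B)^2$. Let $U$ be a Hall $2'$-subgroup of the preimage of $\core_{2'}(H/N')$. Then $H=N'\N_H(U)$, so the subalgebra $F\N_H(U)f$ maps onto $\ol B/\J(\ol B)^2$. It follows that $F\N_H(U)f=\ol B$. Comparing dimensions, we get $U\unlhd H$ and $U=Z_H$.
\end{proof}

\section{Self-equivalences of odd order}
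If $Q$ is elementary abelian, the preceding argument breaks down. For instance, in the examples with normal defect group in \cite{LS}, the irreducible Brauer character has seven lifts. All of them are $2$-rational, but only one has $Q$ in its kernel. So we look for normal subgroups of odd index instead.

By Linckelmann~\cite{Lvar}, the canonical map from the cohomology of a block to its Hochschild cohomology is an isomorphism modulo nilpotent elements. By Lemma~\ref{facts}, $A$ is its own source algebra and has the fusion system of $G$. So this map is the natural map $H^*(G,F)\to\HH^*(\ol A)$. Its image is fixed by twists with linear characters. This gives the following.

\begin{Lemma}\label{nil}
For $\lambda\in X(G)$, the bimodule $\lambda A$ acts trivially on $\HH^*(\ol A)$ modulo nilpotent elements.
\end{Lemma}

The aim of this section is a converse. We begin with a local computation.

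\begin{Lemma}\label{local}
Let $I$ be a group of automorphisms of an $\mathbb F_2$-vector space $V_0$ which fixes a hyperplane $y=0$ pointwise. Let $\hat R$ be the completed local ring of $F\otimes V_0$ at a point fixed by $I$, and let $\Delta:=\hat R\rtimes I$ be the skew group ring. Let $\theta$ be an automorphism of $\Delta$ which fixes $\hat S:=\hat R^I$ pointwise. If $\theta^q$ is inner for some odd $q$, then $\theta$ is inner.
\end{Lemma}
\begin{proof}
We may assume that $I\ne1$. Then $I$ is an elementary abelian group of transvections, say of order $2^r$, and $y$ vanishes at the given point. In suitable coordinates the $i$-th generator of $I$ sends $z_i$ to $z_i+y$ and fixes the other coordinates. The invariant ring is obtained by replacing each $z_i$ with $z_i^2+yz_i$. Thus $y\in\hat S$, and $\hat R$ is free of rank $2^r$ over $\hat S$. Moreover, all squares in the domain $\hat R/y\hat R$ lie in $\hat S/y\hat S$.

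The ring $\Delta$ is complete and local with residue field $F$. So $\theta^q$ is conjugation by some $c\in1+\J(\Delta)$. Conjugation by the $2$-adic power $c^{1/q}$ is a limit of powers of $\theta$, and so it commutes with $\theta$. Hence we may assume that $\theta^q=1$. We show that $\theta=1$.

Let $\mathcal K$ and $\mathcal K_0$ be the fields of fractions of $\hat R$ and $\hat S$. Then $\mathcal K_0\otimes\Delta=\End_{\mathcal K_0}(\mathcal K)$. By the Skolem--Noether Theorem, $\theta$ is conjugation by some $\gamma$ with $\gamma^q\in\mathcal K_0$. Taking determinants and using that $q$ is prime to $2^r$, we may assume that $\gamma^q=1$. Thus $\gamma$ is diagonalizable.

The ring $\Delta$ acts on $\hat R/y\hat R$ by multiplication through a surjection $\Delta\to\hat R/y\hat R$. The kernel is the largest ideal which is nilpotent modulo $y\Delta$, so it is $\theta$-invariant. The induced automorphism of $\hat R/y\hat R$ fixes all squares, hence it is trivial. As $q$ is odd, the fixed ring $\Delta^\theta$ maps onto $\hat R/y\hat R$. Now let $U\ne0$ be an eigenspace of $\gamma$. Then $U\cap\hat R$ is a $\Delta^\theta$-module, and its image in $\hat R/y\hat R$ is a non-zero ideal. This ideal has rank $2^r$ over $\hat S/y\hat S$. It follows that $\dim_{\mathcal K_0}U=2^r$, so $\gamma$ is a scalar.
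\end{proof}

\begin{Proposition}\label{odd}
Let $Q\ne1$ be elementary abelian. Suppose that $\Theta_0\in\Pic(WGe)$ has odd order $q$ and acts trivially on $\HH^*(\ol A)$ modulo nilpotent elements. Then $\Theta:=\cO\otimes_W\Theta_0$ is isomorphic to $\lambda A$ for some $\lambda\in X(G)$.
\end{Proposition}
\begin{proof}
Let $\Psi:=\ol\Theta\otimes_{\ol A}-$. The group $E:=G/Z_GQ$ acts faithfully on $R:=H^*(Q,F)$, which is the ring of polynomial functions on $V:=F\otimes Q$. Put $S:=R^E$. By hypothesis, for every homogeneous $\eta\in H^*(G,F)$ the functor $\Psi$ commutes with the action of $\eta^{2^n}$ on Ext groups once $n$ is large. We apply this to the transfers $\eta=\Tr_Q^G(r)$ with $r\in R$ homogeneous. Here $\res_Q\eta=\sum_{g\in E}gr$, and this is non-zero for suitable $r$.

\textbf{Step 1}: \emph{If $Q$ acts trivially on an $\ol A$-module $Y$, then it acts trivially on $\Psi Y$.}\\
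This is clear if $Y$ is simple. Otherwise $Y$ is an extension with class $\xi\in\Ext^1(Y_2,Y_1)$, and by induction $Q$ acts trivially on $\Psi Y_1$ and $\Psi Y_2$. Choose a transfer $\eta$ with $\res_Q\eta\ne0$. Since $\res_Q\xi=0$, we have $\eta\xi=0$, and so $\eta^{2^n}\Psi(\xi)=0$. But $\Ext^*_{FQ}(\Psi Y_2,\Psi Y_1)$ is a free $R$-module. Hence $\res_Q\Psi(\xi)=0$, as required.

Let $\Lambda:=F[G/Q]e=\Ind_{QZ_G}^G(Fe)$. By Step~1, $\Psi$ restricts to a self-equivalence of the category of $F[G/Q]e$-modules. So $\Lambda$ and $\Psi\Lambda$ have the same indecomposable summands up to multiplicities. By Mackey's formula,
\[\Gamma:=\Ext^*_{\ol A}(\Lambda,\Lambda)=\bigoplus_{g\in E}Rg\]
is a crossed product with a cocycle in $F^\times$. Here $R$ is embedded by induction, and the elements $g$ have degree $0$. The centralizer of $R$ in $\Gamma$ is $R$, the center is $S$, and $H^*(G,F)$ acts through $\res_Q$. The space $\mathcal M:=\Ext^*_{\ol A}(\Lambda,\Psi\Lambda)$ is an invertible graded $\Gamma$-bimodule, where $\Gamma$ acts on the left through $\Psi$. We have $\mathcal M^{\otimes q}\cong\Ext^*_{\ol A}(\Lambda,\Psi^q\Lambda)\cong\Gamma$.

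The automorphism of $S$ induced by $\mathcal M$ fixes a $2^n$-th power of each homogeneous element $\sum_ggr$, and hence the element itself. These elements span a non-zero ideal of the domain $S$. So the automorphism is trivial, and $S$ acts in the same way on both sides of $\mathcal M$.

\textbf{Step 2}: \emph{There is an isomorphism $t\colon\Lambda\to\Psi\Lambda$ such that}
\[\mathcal C:=\{m\in\mathcal M: \Psi(r)m=mr\text{ for all }r\in R\}=tR.\]
The fixed spaces of the elements of $E$ are defined over $\mathbb F_2$. Thus, outside a closed subset of codimension at least $2$ in $V$, the stabilizer $I$ of a point fixes a hyperplane of $Q$ pointwise. Consider such a point, and let $\hat S$ be the completion of $S$ at its image. Then $\hat S\otimes_SR$ is the product of the completions of $R$ along the orbit. Cutting by the idempotent of our point, we see that $\hat S\otimes_S\Gamma$ is Morita equivalent to the ring $\Delta$ of Lemma~\ref{local} (note that $H^2(I,F^\times)=0$). Every invertible bimodule over the local ring $\Delta$ comes from an automorphism. So Lemma~\ref{local} gives an isomorphism of bimodules
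\begin{equation}\label{trivial}
\hat S\otimes_S\mathcal M\cong\hat S\otimes_S\Gamma.
\end{equation}
By flatness, it identifies $\hat S\otimes_S\mathcal C$ with $\hat S\otimes_SR$.

Now $\mathcal C$ is the kernel of a map between finitely generated free graded $R$-modules. So it is reflexive, and it has rank $1$ by \eqref{trivial}. Since $R$ is factorial, $\mathcal C=tR$ for a homogeneous element $t$. Under \eqref{trivial}, $t$ becomes a unit. The element $t^{\otimes q}\in\Gamma$ centralizes $R$, so it is a homogeneous polynomial. It has no zero outside a subset of codimension at least $2$, and hence it is a non-zero constant. Therefore $t$ has degree $0$, and $\Psi^{q-1}(t)\circ\dots\circ\Psi(t)\circ t$ is an isomorphism. Thus $t$ is an isomorphism.

\textbf{Step 3}: \emph{The group $Q$ acts by scalars on $U:=\Theta_0\otimes_{WGe}W[G/Q]e$.}\\
The lifts $W[G/Q]e$ of $\Lambda$ and $U$ of $\Psi\Lambda$ define Bockstein maps $\beta$ of degree $1$ on the Ext groups between these modules. The maps $\beta$ are derivations with respect to composition. They commute with $\Psi$, because $\Psi$ is defined over $W$. On $\Gamma$, the map $\beta$ preserves $R$ and annihilates the elements $g\in E$, since these lift. Applying $\beta$ to $\Psi(r)t=tr$, we get $\beta(t)\in\mathcal C$. So $\beta(t)=ta$ for some $a\in H^1(Q,F)$.

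For $g\in E$ the element $\Psi(g)tg^{-1}$ lies in $\mathcal C$ and has degree $0$. Hence $\Psi(g)t=c\,tg$ with $c\in F^\times$. Applying $\beta$ again, we obtain $ga=ag$. So $a$ is $E$-invariant, and as an element of $\Ext^1(\Lambda,\Lambda)$ it restricts to the homomorphism $x\mapsto a(x)\,\mathrm{id}_\Lambda$ on $Q$. On the other hand, $Q$ acts trivially on $W[G/Q]e$ and on $U/2U$. Thus $\beta(t)$ restricts to $x\mapsto\frac{1-x}2\circ t$. It follows that the idempotent $\frac{1-x}2\in\End_W(U)$ is a scalar modulo $2$. Therefore it is $0$ or $1$.

\textbf{Step 4}: \emph{Conclusion.}\\
Choose $\chi'\in\Irr(A)$ of odd degree with $Q$ in its kernel, and let $\chi$ be its image under $\Theta$. Then $\chi(1)$ is odd. So a suitable power of the $2$-part of $\det\chi$ is a character $\nu\in X(G)$ which extends the scalar action of $Q$ on $U$. Now $\nu^{-1}\Theta$ maps the finite set of irreducible characters with $Q$ in their kernel into itself, and hence onto itself. By Proposition~\ref{Fstar}(a), $\Theta\cong{}_\phi A$ is monomial.

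Let $\gamma$ be the automorphism of $G/Z_G$ induced by $\phi$. Restricting the equations $\Psi(s)t=ts$ for $s\in S$ to $Q$, we see that $\gamma|_Q$ fixes $R^E$ pointwise. By Galois theory, $\gamma|_Q$ is induced by an element of $G$. So we may assume that $\gamma$ is trivial on $Q$. Then it is trivial on $E$ as well, and $\gamma^2=1$. Thus $\Theta^{\otimes2}$ is a twist of $A$ by an element of $X(G)$. Since $q$ is odd, $\Theta$ is a power of $\Theta^{\otimes2}$.
\end{proof}

\section{Determining the Morita equivalences}

\begin{proof}[Proof of Theorem~\ref{twisted}]
Let $H$ be solvable. We show by induction on $|G:Z_G|$ that $M$ is monomial. If one of $Q$ and $Q_H$ is trivial, then $D=D_H=1$ and $A=B=\cO$. So assume that both are non-trivial.

Suppose that $\lambda M\mu\cong M$, where one of $\lambda\in X(G)$ and $\mu\in X(H)$ has prime order. Then Lemma~\ref{graded} applies, $M_1$ is monomial by induction, and $M$ is monomial by Proposition~\ref{Fstar}(b). We may therefore assume that there is no such pair.

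If $\mu\in X(H)$ had order $2$, then Lemma~\ref{mod2} would apply to $M\mu\otimes_BM^*$ and produce such a pair. So $H$ has no subgroup of index $2$. The same argument applies to $G$. By Proposition~\ref{descent}, $M$ is defined over $W$.

Since $H$ is solvable, there is some $\mu\in X(H)$ of odd prime order. The bimodule $\Theta:=M\mu\otimes_BM^*$ is defined over $W$ and has odd order there. By Lemma~\ref{nil} for $B$, it acts trivially on $\HH^*(\ol A)$ modulo nilpotent elements. If $Q$ were elementary abelian, then Proposition~\ref{odd} would give $M\mu\cong\lambda M$, which we have excluded. Hence $\Phi(Q)\ne1$.

Let $N$ and $N'$ be as in Proposition~\ref{frattini}. By induction, the equivalence ${}^NM$ between $\cO[G/N]e$ and $\cO[H/N']f$ is monomial. After a twist by an element of $X(G/N)$, it has trivial source. We apply Theorem~\ref{weiss}(i) to $N\times1\unlhd D\times D_H$ and conclude that $M$ has trivial source. By Proposition~\ref{linear}, $M$ is monomial.

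Finally, the reduction of a monomial isomorphism modulo $\pi$ gives an isomorphism $L_1\to L_2$ which carries $\alpha_1$ to $\alpha_2$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By the Fong--Reynolds reductions in the form due to Puig, every $2$-block of a solvable group is basic Morita equivalent to some $\cO_\alpha L$ with $L$ solvable and $\core_{2'}(L)=1$ (see \cite[Section~10.6]{Lbook}). By Theorem~\ref{twisted}, every Morita equivalence between two such algebras has a source of rank $1$, so it is basic. Composites and inverses of basic Morita equivalences are basic, and basic Morita equivalences preserve defect groups and fusion systems (see \cite[Section~7]{Puig} and \cite[Section~9.11]{Lbook}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{onesimple}]
By \cite[Theorem~1.1]{ZZ}, $B$ is Morita equivalent to a block of a solvable group, and hence to some $\cO_\alpha L$ as above. The pair is unique by Theorem~\ref{twisted}. An algebra which is derived equivalent to a local $\cO$-order is Morita equivalent to it (see \cite{RZ}).
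\end{proof}

\section{Concluding remarks}
Taking trivial cocycles in Theorem~\ref{twisted}, we see that the principal $2$-blocks of two solvable groups $G_1$ and $G_2$ are Morita equivalent if and only if $G_1/\core_{2'}(G_1)\cong G_2/\core_{2'}(G_2)$. We also obtain the Picard groups of all $2$-blocks of solvable groups and of all $2$-blocks with one simple module.

\begin{Corollary}
Let $L$ be solvable with $\core_{2'}(L)=1$, and let $\operatorname{Out}(L)_\alpha$ be the stabilizer of $\alpha\in H^2(L,F^\times)$. Then there is an exact sequence
\[1\longrightarrow\Hom(L,\cO^\times)\longrightarrow\Pic(\cO_\alpha L)\longrightarrow\operatorname{Out}(L)_\alpha\longrightarrow1.\]
\end{Corollary}
\begin{proof}
In view of Theorem~\ref{twisted} and Lemma~\ref{facts}(iv), it suffices to show that an inner monomial automorphism induces an inner automorphism $\gamma$ of $L$. By Lemma~\ref{facts}(iii), we may assume that $\gamma$ is trivial on $D_L$. Then $\gamma$ is given by a cocycle $L/Q_L\to\Z(Q_L)$ which vanishes on a Sylow $2$-subgroup. Such a cocycle is a coboundary.
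\end{proof}

For the examples in \cite{LS} we have $L=A_4\times A_4$ and $\alpha\ne1$, so the Picard group has order $36$.

The approach of \cite{LS} restricts a local symmetric algebra by means of its center. It goes back to Külshammer~\cite{Kuls} and Chlebowitz--Külshammer~\cite{CK}, who showed that such an algebra has dimension at most $8$ if its center has dimension at most $5$. One may ask whether the dimension is always bounded in terms of the center. It is not, so in general this approach needs properties that are special to blocks. We use words which avoid conjugacy classes, as in Bell--Madill~\cite{BM}.

\begin{Proposition}
Over every field $k$ there are split local symmetric algebras of arbitrarily large dimension whose centers have dimension at most $10$.
\end{Proposition}
\begin{proof}
On the alphabet $\mathcal X:=\{0,1,2,3\}\times\mathbb Z/2\mathbb Z$ consider the injective substitution
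\[\sigma(i,b):=(0,i)\,(1,\lfloor i/2\rfloor)\,(2,b)\,(3,i).\]
For $n\ge1$ we regard $w_n:=\sigma^n(0,0)$ as a cyclic word of length $4^n$. Along $w_n$ the first coordinate increases by $1$ modulo $4$. We claim that every word $u$ with $2\le|u|<4^n$ has a rotation which is not a factor of $w_n$. Take a counterexample with $n$ minimal. The first coordinates show that $4$ divides $|u|$, so $n\ge2$. After a rotation, $u=\sigma(u')$, where all rotations of $u'$ are factors of $w_{n-1}$. Hence $u'$ is a single letter $(i,b)$, and $(3,i)(0,i)$ is a factor of $w_n$. This is impossible, since consecutive letters of $w_{n-1}$ have first coordinates of different parity.

Let $s$ be the linear form on the free algebra $k\langle\mathcal X\rangle$ which is $1$ on the rotations of $w_n$ and $0$ on all other words. Let $C$ be the quotient by the largest ideal contained in $\ker s$. Then $C$ is split local and symmetric, and $\dim C>4^n$ since $w_n\ne0$ in $C$. By the claim, $C/[C,C]$ is spanned by $1$, $w_n$ and the eight letters. Thus $\dim\Z(C)=\dim C/[C,C]\le10$.
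\end{proof}

\end{document}
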